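\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{The}{Theorem}[section]
\newtheorem{Pro}[The]{Proposition}
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Cor}[The]{Corollary}
\newtheorem{Def}[The]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\G}{{\cal G}}
\newcommand{\K}{{\cal K}}
\newcommand{\M}{{\cal M}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\e}{\epsilon}
\newcommand{\Sym}{\mathrm{Sym}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\Res}{Res}

\title{Higher rank Donaldson invariants and the Seiberg--Witten invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

This paper addresses the problem of expressing instanton invariants of arbitrary rank through monopole invariants. We work with smooth 4-manifolds, with no complex or symplectic structure and no assumption of simple type. We show that, for every $N$, the Donaldson invariants of the group $PU(N)$ are determined by the Seiberg--Witten invariant and the intersection form.

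The problem has mostly been studied for $N=2$. In dimension three, Marcolli and Wang \cite{MW} used surgery formulae to identify the sum of the corrected Seiberg--Witten invariants of a rational homology sphere with a multiple of its Casson--Walker invariant. In dimension four the relation was conjectured by Witten \cite{Wi}. Pidstrigach and Tyurin \cite{PT} proposed to derive it from non-abelian monopoles, and Feehan and Leness \cite{FL1,FL2} did so under a hypothesis on gluing maps.

For $N\ge3$, numerical invariants were constructed by Kronheimer \cite{Kr} and extended to polynomial invariants by Culler \cite{Cu} (see also \cite{DX}). Mari\~no and Moore \cite{MM} had predicted, on physical grounds, that these are expressions of degree $N-1$ in the Seiberg--Witten invariants. The evidence consists of Kronheimer's calculation for knot surgeries on the $K3$ surface, the rank three results of \cite{DX,DIS}, and Mochizuki's formula \cite{Mo} for the algebraic analogues of the invariants on projective surfaces (see also \cite{GNY}). Zentner \cite{Ze} outlined an approach to the smooth case by induction on $N$.

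Let us fix the notation. Throughout, $X$ is a closed connected oriented smooth 4-manifold with $b_1=0$ and $b^+\ge2$, with a homology orientation. Put $H(X)=H^2(X,\Z)/\hbox{Torsion}$. For $K\in H(X)$, let $SW_X(K)$ be the sum of the Seiberg--Witten invariants of the $\mathrm{Spin}^c$ structures with first Chern class $K$. Moduli spaces of positive dimension are included, and those of odd dimension count as zero.

Let $w\in H^2(X,\Z)$ be {\em coprime to $N$}, which means that its value on some homology class is coprime to $N$. Let $E$ be a Hermitian bundle of rank $N$ with $c_1(E)=w$. The rational Chern classes $c_k$ of the universal $PU(N)$-bundle give classes
\[
\mu_k=c_k/[\hbox{point}]\quad(2\le k\le N),\qquad \mu(h)=c_2/PD(h)\quad(h\in H(X))
\]
on the moduli space of projectively anti-self-dual connections on $E$. These are the observables of \cite{MM}. For a monomial
\[
z=\mu_2^{e_2}\cdots\mu_N^{e_N}\,\mu(h_1)\cdots\mu(h_n),
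\]
the invariant $D^N_{X,w}(z)$ is the value of $z$ on the moduli space of dimension $\deg z$. This condition fixes $c_2(E)$, and the invariant is zero if there is no such bundle. For $z=1$ it is Kronheimer's invariant.

We couple the connection to $N-1$ spinors and localize with respect to the torus that rotates them, one circle at a time. At a fixed point the bundle splits, and three kinds of summands need attention.

\noindent$\bullet$ A summand which carries no spinor is an instanton of lower rank. Its degree need not be coprime to its rank, so it may split again, and then the induction breaks down. We prevent this by introducing all the spinors at the start, subject to linear conditions which stop any summand from holding more spinors than its rank.

\noindent$\bullet$ A summand of rank at least two may carry a monopole. We show that these fixed points disappear under a large harmonic perturbation.

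\noindent$\bullet$ When all summands are line bundles, the fixed set is a product of $N-1$ Seiberg--Witten moduli spaces with a symmetric product of $X$, in general in a lower Uhlenbeck stratum. We compute its contribution by rescaling $X$ according to the lowest eigenvalues of certain Laplacians. The limit is a finite dimensional problem, whose solution is a bordism invariant. The only gluing required is that of smooth instantons at distinct points.

Our main result is the following.

\begin{The}\label{main}
Let $X$ and $X'$ be as above, and let $\varphi:H(X)\to H(X')$ be an isometry with $SW_{X'}\circ\varphi=SW_X$. Let $N\ge2$, let $w$ be coprime to $N$, and let $w'$ be an integral lift of $\varphi(w)$. Then
\[
D^N_{X',w'}(\varphi z)=D^N_{X,w}(z)
\]
for every monomial $z$.
\end{The}

It follows from a formula of the degree predicted in \cite{MM}. Fix a $\mathrm{Spin}^c$ structure $\s_0$ and a class $\lambda\in H^2(X,\Z)$ with $\lambda^2>0$.

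\begin{The}\label{formula}
Let $m_1,\dots,m_{N-1}$ be integers, each larger than a bound which depends on $X,N,w,z,\s_0,\lambda$ and the preceding ones. Then
\[
D^N_{X,w}(z)=\sum_{K_1,\dots,K_{N-1}}SW_X(K_1)\cdots SW_X(K_{N-1})\,P(K_1,\dots,K_{N-1}).
\]
The rational number $P(K_1,\dots,K_{N-1})$ is universal. It depends only on $N$, the $m_j$, the $e_k$, the Euler characteristic and signature of $X$, and the intersection numbers among $K_1,\dots,K_{N-1}$, $w$, $c_1(\s_0)$, $\lambda$, $h_1,\dots,h_n$.
\end{The}

We obtain $P$ as an iterated residue of intersection numbers on moduli spaces of instantons on $\R^4$. We do not evaluate it, so the closed formula of \cite{MM} for manifolds of simple type is not proved here. We also do not treat the classes $c_k/PD(h)$ with $k\ge3$. The gluing hypothesis of \cite{FL1} is not used. In the last section we give some topological applications.

\vskip .2in

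{\bf Acknowledgements} The circle action on non-abelian monopoles comes from \cite{PT,FL1}, and its iteration from \cite{Mo,Ze} and \cite{GK}. The observation that monopoles of higher rank should not contribute is due to Mochizuki and Zentner; the deformation we use is different from Zentner's. Our perturbations are variants of the holonomy perturbations in \cite{Do,Kr}. Section 5 combines the concentration-compactness method of P.-L.~Lions with the gluing construction of Taubes, as presented in \cite{DK}. The use of bordism to prove universality follows \cite{EGL}.

\section{Counting ideal solutions}

In this section we set up the equivariant integrals used in the rest of the paper.

\subsection{Ideal configurations}

Put $r=N-1$. Give $X$ a generic metric of volume one, so that no non-zero rational class has an anti-self-dual harmonic representative. Let ${\cal H}^+$ be the space of harmonic self-dual forms. All connections on $E$ induce a fixed connection, with harmonic curvature, on $\det E$. Let $\G$ be the group of gauge transformations of determinant one.

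We regard $F_A^+$ as a form with values in the Hermitian endomorphisms of $E$, and we write $(\,\cdot\,)_0$ for the part which is trace-free on $E$. Let $W$ be a $\mathrm{Spin}^c$ structure with a fixed connection. For $\Phi\in\Gamma(W^+\otimes E)$, let $q(\Phi)$ be the part of $\Phi\Phi^*$ which is trace-free on $W^+$. Norms without a subscript are $L^2$ norms. The Weitzenb\"ock formula gives
\begin{equation}\label{weitz}
\|D_A\Phi\|^2\ge\|\nabla\Phi\|^2+\langle F_A^+,q(\Phi)\rangle-C\|\Phi\|^2 .
\end{equation}
If $\Phi=(\alpha,\beta)$, the components of $q(\Phi)$ are multiples of $\alpha\alpha^*-\beta\beta^*$ and $\alpha\beta^*$. In rank at least two these are both scalar only if $\Phi=0$. Thus
\begin{equation}\label{proper}
|q(\Phi)_0|\ge c|\Phi|^2\qquad\hbox{in rank}\ge2 .
\end{equation}

A {\em configuration} consists of a connection $A$, at most $r$ spinors $\Phi_j\in\Gamma(W_j^+\otimes E)$, and a parameter in a finite dimensional manifold. An {\em ideal configuration} is a configuration on the bundle with $c_2$ lowered by some $l\ge0$, together with a point of $\Sym^lX$.

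Fix $p>4$. A set of ideal configurations is {\em bounded} if $F_A^+$ and $D_A\Phi_j$ are bounded in $L^p$, the $\Phi_j$ are bounded in $L^2$, and the parameters lie in a compact set. Convergence of a bounded sequence is meant in the sense of Uhlenbeck. After gauge transformations the sequence converges weakly in $W^{1,p}_{loc}$ away from the limiting ideal points, and the Chern--Weil measures, with unit masses added at the ideal points, converge weakly.

\begin{Lem}\label{compact}
\begin{enumerate}
\item A bounded sequence has a convergent subsequence, and its spinors are bounded in $L^\infty$. For the bound on a spinor $\Phi$, the hypothesis on $F_A^+$ may be replaced by the pointwise inequality $\langle F_A^+,q(\Phi)\rangle\ge-C|\Phi|^2$.
\item Along a convergent sequence, sections of an associated bundle which are bounded in $W^{1,2}$ subconverge in $L^2$. The $k$-th eigenvalue of $\nabla^*\nabla$ converges. Its unit eigensections are bounded in $L^\infty$ and subconverge in $L^2$ together with their first derivatives.
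\end{enumerate}
\end{Lem}
\begin{proof}
For connections, (1) is Uhlenbeck's theorem in the form used in Section 3 of \cite{Kr}. Apply (\ref{weitz}) to $|\Phi|^k\Phi$. With $g=|\Phi|^{k+1}$, Kato's inequality bounds $\|dg\|$ by $\frac{k}{k+1}\|dg\|$ plus terms of lower order, and Moser iteration gives the $L^\infty$ bound.

In (2), the Kato and Sobolev inequalities give a uniform $L^4$ bound, so no $L^2$ mass is lost at the ideal points. Sections vanishing near finitely many points are dense in $W^{1,2}$. The min-max principle then gives convergence of the eigenvalues, hence of the norms of the derivatives. The $L^\infty$ bound is again Moser iteration.
\end{proof}

Let $V_1,V_2$ be auxiliary Hermitian bundles on $X$. A {\em transport} is an operator $\Gamma(V_1\otimes E)\to\Gamma(V_2\otimes E)$ of the form
\[
(S\Phi)(x)=\int_{T_xX}\bigl(k(x,v)\otimes\mathrm{Par}_v\bigr)\Phi(\exp_xv)\,dv .
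\]
Here $k$ is smooth with compact support in $TX$, and $\mathrm{Par}_v$ is parallel transport by $A$ back along the geodesic. Transports map $L^2$ to $L^\infty$, uniformly in $A$, and their adjoints are transports. Almost every geodesic from $x$ misses the ideal points, so along a convergent sequence $S\Phi$ converges locally uniformly away from these points.

A {\em splitting} of $(A,\Phi_1,\dots,\Phi_j)$ is a parallel orthogonal decomposition of $E$ in which each $\Phi_i$ lies in one summand. A {\em word} in unit spinors $\Phi_1,\dots,\Phi_{j-1}$ is a composition of transports and of the $L^2$ projections onto the lines $\C\Phi_i$, $i<j$, which begins and ends with a transport.

\begin{Lem}\label{span}
The images of $\Phi_j$ under all words span a dense subspace of the sections of one summand of a splitting, and this summand contains $\Phi_j$.
\end{Lem}
\begin{proof}
The orthogonal projection $\pi$ onto the closed span commutes with all words. Multiplication operators are strong limits of transports, so $\pi$ is a measurable endomorphism of $E$ fixing $\Phi_j$. It commutes with $\mathrm{Par}_v$ for almost all $v$, so it is parallel. It commutes with the projection onto $\C\Phi_i$, so $\pi\Phi_i$ is $0$ or $\Phi_i$.
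\end{proof}

\subsection{Marked points}

We represent the factors of $z$ as follows. To a factor $\mu_k$ assign a point $\Sigma\subset X$. To a factor $\mu(h)$ assign $k=2$ and a surface $\Sigma$, the zero set of a section of a line bundle of class $h$. Take these submanifolds in general position.

For each factor, add to the unknowns a {\em marked point} $y\in\Sigma$ and a full flag in $E_y$. Add to the equations a {\em marked equation}, initially $0=0$. It takes values in the sum of the tangent bundle of the flag manifold and $k$ line bundles associated to roots. The Euler class of this bundle integrates over the flag manifold to the Weyl symmetrization of the product of the $k$ roots, and such symmetrizations span $H^{2k}(BPU(N),\Q)$. When $y$ is an ideal point, we drop the flag and the marked equation.

Lowering $c_2$ by one reduces the expected dimension by $4N$, and increases it by $2$ for each spinor. The position of the new ideal point contributes $4$. A marked point which meets it contributes a further $2k-4$. This is zero for surfaces and at most $2N-4$ for points, and the points are distinct. Hence each unit of lost charge costs at least
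\begin{equation}\label{codim}
4N-2r-4-(2N-4)=2
\end{equation}
dimensions.

In the absence of spinors, the count of marked instantons, after generic perturbation, agrees with the count by any other geometric representatives. Indeed, if one marked equation and its flag are omitted, the solutions form a cycle of dimension $2k<4N$ on which $y$ is never an ideal point. Both counts evaluate the same characteristic class on this cycle.

Thus $D^N_{X,w}(z)$ is a universal linear combination of counts of marked instantons. We fix one of these counts and call it $D$. From now on the marked data are always present but not written. Stabilizers and fixed sets refer to the configuration without them.

\subsection{Equivariant integrals}

\begin{Def}
A gauge equivariant term is {\em tame} if it is a smooth map from $W^{k,p}$ configurations to $W^{k,p}$ sections for all $k\ge1$, and if along any convergent sequence it is uniformly bounded and converges almost everywhere. A {\em problem} is a system
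\[
(F_A^+)_0=Q,\qquad D_A\Phi_j=R_j,\qquad \gamma=0
\]
on an open set of ideal configurations, where $Q,R_j,\gamma$ are tame and $\gamma$ has values in a bundle of finite rank. Solutions are taken modulo $\G\times\Gamma$, where $\Gamma$ is a torus. We require that stabilizers be finite, and that the spinors generate a parallel subbundle of rank at least $N-1$.
\end{Def}

In Sections 4--6 the unknowns also include a choice of unit eigensections for some simple eigenvalues, and these take over the role of the spinors in the last condition. By Lemma \ref{compact}, the solution space of a problem is locally compact. We use the orientation of the instanton operator from \cite{Do,Kr} and the complex orientations of the Dirac operators.

Iterated transports of the spinors, and the vectors dual to exterior products of $N-1$ of them, span $E$ at every point which is not ideal. Polynomial expressions in these sections therefore span a dense subspace of the target of each equation. The integrals of the invariant expressions separate $\G$-orbits, since two configurations with the same integrals are related by a unitary operator which intertwines all transports.

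Multiply such expressions by cut-off functions of finitely many integrals, and extend from a slice for the action of $\Gamma$. This gives tame multivalued perturbations, in the sense of \cite{CMS}, which span the cokernel near any given solution. The perturbations of a marked equation are built in the same way from the values at $y$ and the flag. They need to be continuous only where $y$ is not ideal.

Suppose that the solution space is compact, of expected dimension $0$ or $1$. We treat the strata in order, starting from the lowest. At each step the solutions in the stratum form a compact set, and finitely many small perturbations make it regular. By (\ref{codim}), all lower strata become empty. So in dimension $0$ there is a rational count, with weights the reciprocals of the orders of the stabilizers. It is invariant under tame deformations with compact solution space.

Now let a second torus $T$ act on the problem. Let $\alpha$ be a polynomial in the first Chern classes of equivariant line bundles. If the solution space is compact, we define $\int\alpha\in H^*(BT,\Q)$ as follows. To pair it with a product of projective spaces in $BT$, form the associated family of problems over that product. Then impose one further equation for each line bundle in a monomial of $\alpha$, and count.

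In general, let $F$ be a compact open subset of the set of $T$-fixed solutions. Choose a compact invariant neighbourhood ${\cal N}$ of $F$ in the solution space, with no other fixed points. Taking Fourier components of the separating functions above, we find a tame equivariant map $\zeta$ which has no zero on $\partial{\cal N}$ and has values in a representation $Y$ without zero weights. Put
\begin{equation}\label{loc}
\int_F\alpha=e(Y)^{-1}\int_{{\cal N}\cap\{\zeta=0\}}\alpha .
\end{equation}
This is a rational function on the Lie algebra of $T$.

\begin{Pro}\label{rules}
The integral (\ref{loc}) is independent of the choices, and has the following properties.
\begin{enumerate}
\item It is additive in $F$. It is invariant under tame equivariant deformations along which the sets $F$ form a compact open subset of the fixed solutions.
\item Imposing an equation with values in a sum of line bundles has the same effect as multiplying $\alpha$ by the Euler class of that sum.
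\item If $F$ is the $T$-fixed part of a compact, open, $T$-invariant subset of the fixed set of a subtorus $T'$, then $\int_F\alpha$ has poles only along weights which are non-trivial on $T'$.
\item For the family associated to a principal torus bundle over a closed oriented manifold $B$, the integral is obtained by adding the Chern classes of the bundle to the equivariant parameters and integrating over $B$.
\end{enumerate}
\end{Pro}
\begin{proof}
For compact problems, (2) follows by deforming the extra equation to $0=0$. Applying this to $\zeta\oplus\zeta'$ shows independence of $\zeta$. We may choose $\zeta$ without zeros outside an arbitrarily small neighbourhood of $F$, which gives independence of ${\cal N}$ and additivity. Choosing ${\cal N}$ and $\zeta$ for a whole deformation gives (1), and (2) follows in general. In (3), choose ${\cal N}$ with no $T'$-fixed point on its boundary, and use only weights non-trivial on $T'$.

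For (4), perturb the problem $\{\zeta=0\}$ generically over a product of projective spaces, using a rapidly convergent series of perturbations. By (\ref{codim}) the solutions form a rational cycle. The count over $B$ is the intersection number of its image with a generic classifying map.
\end{proof}

\section{The monopole cobordisms}

In this section we express $D$ through the fixed points at which $E$ is a sum of line bundles.

\subsection{The equations}

For $j=1,\dots,r$, let $W_j$ be $\s_0$ twisted by the line bundle of class $m_j\lambda$, and put
\[
M_j=\Bigl\lceil\frac{N+1}{2N}\,m_j^2\lambda^2\Bigr\rceil,\qquad
n_j=\mathrm{Ind}_\C(W_j\otimes E)-(j-1)M_j .
\]
We use operators of index $n_j$ of the form
\[
\DD_j\Phi=\Bigl(D_A\Phi+S_j\Phi,\ \bigl(\langle S_{jim}\Phi,\Phi_i\rangle\bigr)_{i<j,\ 1\le m\le M_j}\Bigr),
\]
where $S_j$ and $S_{jim}$ are finite linear combinations of words in $\Phi_1,\dots,\Phi_{j-1}$.

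Apply to $\tr_{W_j}(\Phi_j\Phi_j^*)$ a transport on $\mathrm{End}(E)$ whose kernel is non-negative, and positive for $|v|\le\mathrm{diam}\,X$. Divide the result by its pointwise trace. This gives a tame non-negative endomorphism $\Pi_j$ of trace one. In any splitting it is supported in the summand containing $\Phi_j$.

Fix $\eta_1,\dots,\eta_r\in{\cal H}^+$ of norm at most one. The unknowns are $A$, the $\Phi_j$, and $s\in\C^r$, and the equations are
\begin{equation}\label{master}
\|\Phi_j\|=1,\qquad \DD_j\Phi_j=0,\qquad
(F_A^+)_0=\sum_{j}\bigl(|s_j|^2q(\Phi_j)+\eta_j\Pi_j\bigr)_0 .
\end{equation}
The torus $\Gamma=U(1)^r$ acts with weight $1$ on $\Phi_j$ and $-1$ on $s_j$. The torus $T=U(1)^r$ acts on $s$, with equivariant parameters $t_j$. Let $\xi_j$ be the hyperplane class of $[\Phi_j]$. Then $s_j$ is a section of a line bundle of class $t_j-\xi_j$.

Let $\M_j$ be the system obtained by setting $s_{j+1}=\dots=s_r=0$, and let $T_j$ be the product of the first $j$ circles of $T$. Let $G_j$ be the set of ideal solutions of $\M_j$ which have a splitting
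\begin{equation}\label{split}
E=L_1\oplus\dots\oplus L_{j-1}\oplus E',
\end{equation}
with $\Phi_i$ in the line bundle $L_i$ for $i<j$, and all other spinors in $E'$.

A summand is {\em pure} if $s_i=0$ for every $\Phi_i$ in it. A {\em large} splitting is a refinement $E'=E_1\oplus E_2$ of (\ref{split}), in which $E_1$ contains $\Phi_j$ and has rank at least two. We allow $E_2=0$, but in that case we require $s_i=0$ for a specified $i<j$. In either case there is a pure summand other than $E_1$.

Fix the topological type of a large splitting, and let $\theta\in{\cal H}^+$. Let $G_j^*(\theta)$ be the set of ideal solutions of that type, after the term $(\theta\pi_{E_1})_0$ has been added to the curvature equation of $\M_j$. Here $\pi_{E_1}$ is the projection onto $E_1$.

\begin{Lem}\label{apriori}
The set $G_j$ is compact. The set $G_j^*(\theta)$ is empty for large $\|\theta\|$, and the union of these sets over all $\theta$ is compact. The bounds on $\theta$, $s$ and $\|F_A^+\|_{L^\infty}$ do not depend on $\eta$ or on $\DD_{j+1},\dots,\DD_r$.
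\end{Lem}
\begin{proof}
Put $\Psi=(s_i\Phi_i)_i$ and $Q=\sum|s_i|^2q(\Phi_i)$. The non-zero components of $\Psi$ lie in different summands of (\ref{split}), and $E'$ has rank at least two. So (\ref{proper}) gives $|Q_0|\ge c|\Psi|^2$.

For bounded $\theta$, the difference $F_A^+-Q_0$ is bounded, and $\|D_A\Psi\|_{L^\infty}\le C\|\Psi\|$. Hence (\ref{weitz}) gives $\|\Psi\|_{L^4}^4\le C\|\Psi\|^2$, which bounds $s$. Lemma \ref{compact} now bounds $\Psi$ in $L^\infty$, hence $F_A^+$, hence every $\Phi_i$. Splittings pass to limits, so we have compactness.

For arbitrary $\theta$, write the equation as
\[
F_A^+=\omega\cdot1+Q+\theta\pi_{E_1}+\sum\eta_i\Pi_i
\]
with a scalar form $\omega$. The trace on the pure summand shows that $\|\omega\|\le C(\|F_A^+\|+1)$ and that the harmonic part of $\omega$ is bounded. By (\ref{weitz}),
\[
\langle F_A^+,Q\rangle\le C\|\Psi\|^2\le C\|Q\|\le C(\|F_A^+\|+\|\theta\|+1).
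\]
The pairing $\langle\tr F_A^+,\omega\rangle$ is bounded, because $\tr F_A^+$ is harmonic. The pairing $\langle F_A^+,\theta\pi_{E_1}\rangle$ is a multiple of $c_1(E_1)\cdot\theta$. So pairing the equation with $F_A^+$ gives $\|F_A^+\|^2\le C(\|\theta\|+1)$.

The trace-free part of the equation on $E_1$, together with (\ref{proper}), gives $\|Q|_{E_1}\|\le C(\|F_A^+\|+1)$. The trace on $E_1$ then gives $\|\theta\|\le C(\|F_A^+\|+1)$. Hence $\|\theta\|$ is bounded.
\end{proof}

These bounds leave a finite list of possible topological types for splittings in $G_j$. We consider $G_j^*(\theta)$ only for the types in this list.

\subsection{Independence of the spinors}

Call $(A,\Phi_1,\dots,\Phi_j)$ {\em good} if no summand of any splitting contains more spinors than its rank. This is an open condition. If $j=r$, the spinors of a good configuration generate a subbundle of rank at least $N-1$, and at most one summand contains no spinor.

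\begin{Pro}\label{good}
The operators $\DD_1,\dots,\DD_r$ can be chosen in turn, with $m_j$ any integer above a bound depending on the earlier choices, so that the following holds. All $n_j$ are positive, and for small $\eta$ every point of the sets $G_j$ and $G_j^*(\theta)$ is good.
\end{Pro}
\begin{proof}
Take $\eta=0$. Then the definitions of $G_j$ and $G_j^*(\theta)$ make sense without the spinors $\Phi_{j+1},\dots,\Phi_r$. Let $\bar G_j$ be the union of these truncated sets. Its points are good, since the $j$ spinors lie in different summands of (\ref{split}).

Let $\K_0$ be the space of ideal instantons. Let $\K_j$ be the union of $\bar G_j$ with the set of unit solutions of $\DD_j\Phi_j=0$ over $\K_{j-1}$. These sets are compact. We choose $\DD_j$ inductively so that $\K_j$ is good. This suffices, since all limit points of $G_j$ and $G_j^*(\theta)$ as $\eta\to0$ lie in $\K_r$.

First we bound the dimension of $\K_{j-1}$. It is a finite union of solution sets of elliptic systems. Apart from a bounded number of finite dimensional variables and conditions, the linearization of each system is
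\[
{\cal D}+{\cal B},\qquad {\cal D}=(d_A^*+d_A^+)\oplus D_A\oplus\dots\oplus D_A .
\]
The operator ${\cal B}$ is uniformly bounded on $L^2$. This is because the spinors are bounded in $L^\infty$, and the derivative of $S\Phi$ in the direction of a 1-form $a$ has norm at most $C\|a\|\,\|\Phi\|_{L^\infty}$ for any transport $S$.

So the dimension of the kernel is at most the number of eigenvalues of ${\cal D}^*{\cal D}$ below a constant. On 1-forms this number differs by the index from the corresponding number on $\Omega^0\oplus\Omega^+$. On $\Omega^0\oplus\Omega^+$ and on positive spinors, the Weitzenb\"ock formulae involve the curvature of $A$ only through $F_A^+$, which is bounded. By Lemma \ref{compact} the number is uniformly bounded.

The same holds for the systems restricted to split configurations. Kuranishi's construction therefore gives a number $d$ such that, for each type of splitting, the corresponding points of $\K_{j-1}$ are covered by countably many smooth families of split configurations of dimension at most $d$.

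Suppose that a solution $\Phi_j$ over $\K_{j-1}$ is not good. Then $\Phi_j$ lies in a summand $E_a$ which cannot be split further, and which contains exactly $k=\mathrm{rank}\,E_a$ of the earlier spinors. The operator $\DD_j$ restricts to
\begin{equation}\label{restricted}
\Gamma(W_j^+\otimes E_a)\to\Gamma(W_j^-\otimes E_a)\oplus\C^{kM_j}.
\end{equation}
Only finitely many topological types of $E_a$ occur over $\K_{j-1}$. Hence the index of (\ref{restricted}) is
\[
\tfrac k2m_j^2\lambda^2+O(m_j)-kM_j\le-\tfrac{k}{2N}m_j^2\lambda^2+O(m_j),
\]
which is less than $-d$ for large $m_j$. Also $n_j>0$ for large $m_j$, because $(N-2)(N+1)<N^2$.

By Lemma \ref{span}, variations of $S_j$ and $S_{jim}$ span a dense subspace of the target of (\ref{restricted}) at every such solution. Apply the Sard--Smale theorem to a Banach space of rapidly convergent series of words, over each of the countably many families. For a generic series there is no solution that fails to be good. By compactness the same is true for a long finite truncation of the series.
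\end{proof}

Now take $\eta$ small and generic. Suppose that a good solution has two pure summands $E_a,E_b$, of ranks $k_a,k_b$. Taking traces in (\ref{master}), we find that
\begin{equation}\label{slope}
\frac1{k_a}\sum_{\Phi_i\in E_a}\eta_i-\frac1{k_b}\sum_{\Phi_i\in E_b}\eta_i
\end{equation}
lies in a fixed countable subset of ${\cal H}^+$. At least one of the sums is non-empty, so generic $\eta$ excludes this.

For $G_j^*(\theta)$, the expression (\ref{slope}) changes by $0$ or $\pm\theta$. Since $b^+\ge2$, we can choose a ray of values of $\theta$ along which two pure summands are again excluded.

A stabilizer of positive dimension in $\G\times\Gamma$ would give a non-zero trace-free parallel endomorphism supported on pure summands, and so two such summands. Hence stabilizers are finite, and our systems are problems near all the sets considered.

\subsection{The residue formula}

Let $F_j\subset G_j$ be the set where $\Phi_j$ lies in a summand of rank one. Let $F_0$ be the solution space of $\M_0$. By Proposition \ref{good}, we have $F_{j-1}=G_j\cap\{s_j=0\}$. On $F_j$ the last summand is pure, so $s_1,\dots,s_j$ are non-zero. Put
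\[
\alpha=\prod_j\xi_j^{\,n_j-1},\qquad \ell_j=-\frac{t_1+\dots+t_{j-1}}{N-j+1}.
\]
Let $I_j\in\Q(t_1,\dots,t_j)$ be the integral $\int_{F_j}\alpha$ for the problem $\M_j$ and the torus $T_j$.

\begin{The}\label{residue}
We have $I_0=D/N$ and $I_{j-1}=-\Res_{t_j=\ell_j}I_j$. Hence
\[
D=(-1)^rN\,\Res_{t_1=\ell_1}\cdots\Res_{t_r=\ell_r}I_r .
\]
\end{The}
\begin{proof}
In $\M_0$, deform $\eta$ to zero and turn on a small generic holonomy perturbation of \cite{Kr}. This is a tame deformation, and no reducible connection occurs, because $w$ is coprime to $N$. Perturb the marked equations independently of the spinors. Over each of the finitely many marked instantons we then have a tower of projectivized linear problems, of indices $n_1,\dots,n_r$. Integrating over $\Phi_r,\dots,\Phi_1$ in turn, $\alpha$ gives $1$. The stabilizer is $\Z_N$, so $I_0=D/N$.

Let $T'\subset T_j$ be the subtorus $t_j=\ell_j$. On $G_j$ its action is undone by $\Gamma$ and the gauge transformations which are scalar on the summands of (\ref{split}). The weights of such a compensating action are locally constant on the fixed set. So $G_j$ is a compact open subset of the $T'$-fixed set of $\M_j$. By Proposition \ref{rules}(3), the residues along $t_j=\ell_j$ of the contributions of its $T_j$-fixed parts add up to zero.

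A point of $G_j$ is fixed by $T_j$ exactly when some splitting has a pure summand. So the fixed parts are $F_{j-1}$, $F_j$ and the sets $G_j^*(0)$.

Consider a part of $G_j^*(0)$ where $E_1$ has rank $k$ and contains the spinors $\Phi_i$ with $i\in J$. For any good configuration, let $\pi$ be the Hermitian endomorphism of pointwise trace $k$ which minimizes
\[
\|\nabla\pi\|^2+\sum_{i\in J}\|\pi\Phi_i-\Phi_i\|^2+\sum_{i\notin J}\|\pi\Phi_i\|^2 .
\]
A trace-free parallel Hermitian endomorphism which kills all the spinors is zero. So the functional is coercive, locally uniformly by Lemma \ref{compact}. The argument of that lemma, applied to the linear equation for $\pi$, shows that $\pi$ is tame. On split configurations of the given type we have $\pi=\pi_{E_1}$.

Add $(\theta\pi)_0$ to the curvature equation, and let $\theta$ grow along the chosen ray. By Lemma \ref{apriori} this deforms the fixed set compactly to the empty set. So its contribution is zero.

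It remains to treat $F_{j-1}$ inside $\M_j$. Put $u=t_j-\ell_j$ and $v=\xi_j-\ell_j$. A multiple of $v$ is the class of a line bundle of weight zero along $F_{j-1}$. Finitely many invariant multisections of this bundle have no common zero there, so $\int_{F_{j-1}}v^m\alpha=0$ for some $m$. Since $u-v$ is the class of the equation $s_j=0$, Proposition \ref{rules}(2) gives
\[
u^m\int_{F_{j-1}\subset\M_j}\alpha=\sum_{b=0}^{m-1}u^{m-1-b}\int_{F_{j-1}\subset\M_{j-1}}v^b\alpha .
\]
The integrals on the right do not involve $t_j$. So the residue of the contribution of $F_{j-1}$ is $I_{j-1}$.
\end{proof}

\section{The abelian fixed points}

In this section we separate the Seiberg--Witten invariants from $I_r$. Fix line bundles $L_1,\dots,L_N$ with product $\det E$. Put $E_0=\bigoplus L_i$, and suppose that $l=c_2(E)-c_2(E_0)\ge0$. The integral $I_r$ is a sum over these types.

\subsection{The reduced problem}

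Let $A_0$ be a split connection on $E_0$ whose $N$ summands have different curvature forms. Let $A$ be an ideal connection near $\{A_0\}\times\Sym^lX$. By Lemma \ref{compact}, the lowest eigenvalue of $\nabla^*\nabla$ on $\mathrm{Hom}(L_i,E)$ is simple. We add to the unknowns a map $U=(u_1,\dots,u_N):E_0\to E$ made of lowest eigensections. Thus
\begin{equation}\label{eigen}
\nabla^*\nabla U=U\Lambda,\qquad \|u_i\|=1,\qquad \int_X\det U>0,
\end{equation}
with $\Lambda$ a constant diagonal matrix. The map $U$ is unique up to the diagonal torus $T_c\subset SU(N)$.

Let $\mathfrak p$ be the complement of $\su(E_0)$ in $\mathrm{End}(E_0)$ spanned by the Hermitian endomorphisms and $i\cdot1$. Wherever $U$ is close to a special unitary map, there is a unique gauge in which
\begin{equation}\label{ugauge}
U=1+f,\qquad A=A_0+a,\qquad f\in\mathfrak p\hbox{ small}.
\end{equation}
In this gauge the linearization of (\ref{eigen}) at $(A_0,1)$ is $\nabla^*\nabla f+d^*a=\Lambda$, together with the normalizations. It is equivalent to $d^*a=0$, $f=0$, $\Lambda=0$. So the $\su$-component $\Theta'=(U^*\nabla U)_{\su}$ is, to first order, the coordinate on the Coulomb slice.

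Let $\Psi=(\Psi_1,\dots,\Psi_r)$ be spinors with no normalization, rotated by a torus $T_f=U(1)^r$. Choose invariant finite dimensional spaces $V'$ and $V''$ of smooth sections which span the cokernels of $d_{A_0}^+$ and $D_{A_0}$. Let $\gamma'$ and $\gamma''$ be the orthogonal projections onto the kernels of
\[
(a,v')\mapsto(d^*a,\ d^+a-v'),\qquad(\psi,v'')\mapsto D_{A_0}\psi-v''.
\]
The {\em reduced problem} consists of (\ref{eigen}) and
\begin{align}
(F_A^+)_0&=\bigl(U((F_{A_0}^+)_0+v')U^*\bigr)_0,&\gamma'(\Theta',v')&=0,\label{curv}\\
D_A\Psi&=Uv'',&\gamma''(U^*\Psi,v'')&=0.\label{dirac}
\end{align}

At the solution $(A,U,\Psi,v',v'')=(A_0,1,0,0,0)$, the linearization modulo gauge is invertible. We orient the problem so that this solution counts positively for $l=0$, and by Donaldson's addition of instantons \cite{Do} for $l>0$.

Abelian connections with bounded $F^+$ do not bubble. So, by the inverse function theorem, $\{A_0\}\times\Sym^lX$ is open in the fixed set of $T_c\times T_f$. Let $Z({\bf a},{\bf t})$ be the integral of $1$ over it, where ${\bf a}$ and ${\bf t}$ are the parameters of $T_c$ and $T_f$.

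Write (\ref{dirac}) as $\DD(\Psi,v'')=0$. For solutions of (\ref{curv}) near the fixed set we have
\begin{equation}\label{coercive}
\|\Psi\|_{W^{1,2}}+|v''|\le C\|\DD(\Psi,v'')\|.
\end{equation}
Otherwise (\ref{weitz}) and Lemma \ref{compact} would produce an element of the kernel at $A_0$. So $\Psi=0$ on all these solutions, and $Z$ has poles only along weights of $T_c$.

\subsection{Separation of the monopoles}

Embed $T$ diagonally in $T_c\times T_f$, so that the $L_j$-component of $\Psi_j$ has weight zero. Let $e({\bf a},{\bf t})$ be the equivariant Euler class of the part of the index of $(d_{A_0}^*+d^+_{A_0})\oplus D_{A_0}$ on which $T$ acts non-trivially. It is a product of powers of weights. By the index theorem, the exponents depend only on $\chi(X)$, $\sigma(X)$ and the intersection numbers among the $c_1(L_i)$ and $c_1(W_j)$.

\begin{Pro}\label{abelian}
Let $B_j$ be a generic Seiberg--Witten moduli space for $W_j\otimes L_j$. Let $\nu_j$ be its canonical class of degree two, and put $B=\prod B_j$. The contribution of the type $(L_i)$ to $I_r$ is
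\[
\pm\prod_jt_j^{\,n_j-1}\prod_{i<j}(t_j-t_i)^{M_j}\int_B\frac{Z(t+\nu,t)}{e(t+\nu,t)} .
\]
The sign depends only on $l$, $\chi(X)$, $\sigma(X)$ and the same intersection numbers.
\end{Pro}
\begin{proof}
We make three changes to the problem, using Proposition \ref{rules}.

{\em Step 1.} Near $F_r$ all $s_j$ are non-zero. So we may use $\Psi_j=s_j\Phi_j$ as unknowns and forget $\Gamma$. We have $\xi_j=t_j$. The finite dimensional components of $\DD_j$ have weights $t_j-t_i$ and vanish on fixed configurations. Removing them gives the factor $\prod(t_j-t_i)^{M_j}$.

On fixed configurations the curvature equation has the form
\[
\sum_iC_{ji}F^+_{L_i}=q(\Psi_j)+\eta_j',\qquad C_{ji}=1+\delta_{ji}\qquad(1\le i,j\le r).
\]
Deform $C$ linearly to the identity and the $S_j$ to zero. At the same time move the $\eta_j'$ along generic paths to generic self-dual forms. This deformation extends to a tame one, by using the terms $\tr q(\Psi_i)\,\Pi_j$ and $\eta_j'\Pi_j$.

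Since $C^{-1}$ stays positive definite, the first part of the proof of Lemma \ref{apriori} gives compactness of the fixed set. A solution with $\Psi_j=0$ would force the harmonic part of $\eta_j'$ to take a prescribed value, and a generic path avoids this because $b^+\ge2$. At the end the fixed set is $B\times\Sym^lX$, cut out transversely among fixed configurations.

Write $(A_b,\Psi_b)$ for the solution $b\in B$. Translate each $B_j$ by a generic 1-form, compensating in the connection on $W_j$. As $B$ is finite dimensional, the $N$ summands of $A_b$ then have different curvature forms for every $b$.

{\em Step 2.} Add to the unknowns a point $b\in B$ and a map $U$ as in (\ref{eigen}), defined with $A_b$ in place of $A_0$. Put $\Theta=(\Theta',U^*\Psi-\Psi_b)$. On the Coulomb slice, the weight zero part of the linearized equations has kernel
\[
N_b\cong T_bB\oplus\mathrm{Lie}(T_c)\Psi_b .
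\]
Add the equation $\Theta\perp N_b$.

At a point of the fixed set, the derivative of this equation with respect to $b$ and the phases of $U$ is invertible. The lowest eigenvalues are uniformly isolated, so the equation has uniformly bounded second derivatives in these variables. It is continuous in $(A,\Psi)$ by Lemma \ref{compact}. Hence near the fixed set it determines $(b,U)$ uniquely and transversely, and the problem is unchanged.

{\em Step 3.} Since $b_1=0$, the universal line bundle on $B_j\times X$ is the product of $L_j$ with a line bundle on $B_j$. We can therefore join the family $A_b$ linearly to a constant family $A_0$, by connections $A_{b,\tau}$ with $0\le\tau\le1$ and $A_{b,1}=A_b$. For generic $A_0$ the summands have different curvatures throughout.

Define $U$ and $\Theta$ using $(A_{b,\tau},\tau\Psi_b)$, and put
\[
{\cal F}_\tau(A,\Psi,U)=\Bigl(\bigl(F_A^+-\tau\sum_j\tr q(\Psi_j)(u_ju_j^*-u_Nu_N^*)\bigr)_0,\ D_A\Psi\Bigr).
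\]
Let ${\cal D}_{b,\tau}$ be the weight zero part of its linearization on the slice. Enlarge $V'\oplus V''$ until its weight zero part $V^0$ spans the cokernel of every ${\cal D}_{b,\tau}$. The kernels of the operators $(\Theta,v)\mapsto{\cal D}_{b,\tau}\Theta-v$ then form a bundle over $B\times[0,1]$.

Choose a smooth family of equivariant $L^2$-bounded projections $\gamma$ onto this bundle. We require that $\gamma$ be orthogonal at $\tau=0$, and have kernel $\{v=0,\ \Theta\perp N_b\}$ at $\tau=1$. Consider the problems
\[
{\cal F}_\tau(A,\Psi,U)=U\cdot\bigl({\cal F}_\tau(A_{b,\tau},\tau\Psi_b,1)+v\bigr),\qquad\gamma(\Theta,v)=0,\qquad v\in V^0,
\]
where $U$ acts as in (\ref{curv}) and (\ref{dirac}).

For each $b$ and $\tau$, the configuration $(A_{b,\tau},\tau\Psi_b,1,0)$ is a solution, and is non-degenerate among fixed configurations. At $\tau=1$ the weight zero linearization is that of Step 2, with $v$ and the equation $v=0$ added. So non-degeneracy also holds along the linear path from that problem. Thus $B\times\Sym^lX$ remains open in the fixed set, and the integral is unchanged.

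At $\tau=0$ we have a family associated to the $T_c$-bundle over $B$ with Chern classes $\nu_j$. Its fibre differs from the reduced problem only by the components of $v',v'',\gamma',\gamma''$ of non-zero weight. By Proposition \ref{rules}(2) the integral for the fibre is $Z/e$. Proposition \ref{rules}(4) now gives the formula.

Up to a reordering of factors, the sign compares two orientations of the instanton operator at $A_0$. One is the orientation determined by $w$. The other is given by the homology orientation on the diagonal and the complex orientation off the diagonal. Under direct sums, the orientation of \cite{Do} changes by a sign which depends only on $\chi$, $\sigma$, the ranks, and the product of the first Chern classes (\cite{Do}, Section 3, and \cite{JTU}, Theorem 4.6). This gives the last assertion.
\end{proof}

\section{Geometric limits and gluing}

In this section a {\em solution} is an ideal solution of (\ref{eigen}) and (\ref{curv}) in a small compact neighbourhood of $\{A_0\}\times\Sym^lX$. The function $\|\nabla U\|$ vanishes exactly on this fixed set. We describe the solutions with $\|\nabla U\|\le\e$ as $\e\to0$.

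\subsection{Geometric limits}

A {\em framed instanton} is an anti-self-dual $SU(N)$-connection of finite energy on $\R^4$, together with a bounded harmonic map $U$ from the trivial bundle whose limit at infinity is special unitary. Bounded harmonic sections correspond bijectively to their limits at infinity, so this is the usual notion. The moduli space in charge $k$ is a smooth manifold of dimension $4Nk$. In the gauge (\ref{ugauge}) we have $a=O(|x|^{-3})$ and $f=O(|x|^{-2})$, with the corresponding bounds on derivatives. We call $\|\nabla U\|^2$ the {\em size} of the instanton.

\begin{The}\label{limits}
Consider a sequence of solutions with $\|\nabla U\|\le\e\to0$. After passing to a subsequence, there are finitely many sequences of points $x_i\in X$, with $\mathrm{dist}(x_i,x_j)/\e\to\infty$ for $i\ne j$, and with the following properties.

\noindent(a) Rescaled by $1/\e$ around $x_i$, the solutions converge to an ideal framed instanton of total charge $k_i\ge1$, and $\sum k_i=l$. Around points whose distance from all $x_i$ is large compared with $\e$, the limit is trivial.

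\noindent(b) Let $\Omega_R$ be the complement of the balls $B(x_i,R\e)$. For large $R$ and small $\e$ the gauge (\ref{ugauge}) exists on $\Omega_R$, and
\[
\lim_{R\to\infty}\limsup_{\e\to0}\ \e^{-1}\bigl(\|a\|_{W^{1,4/3}(\Omega_R)}+\|f\|_{W^{2,4/3}(\Omega_R)}+|v'|\bigr)=0 .
\]

\noindent(c) The numbers $\e^{-2}\|\nabla U\|^2$ converge to the sum of the sizes of the limits.
\end{The}
\begin{proof}
We may assume that the sequence converges to a point of the fixed set. The maps $U$ are uniformly bounded, and $|\Lambda|\le\e^2$. The only parallel endomorphisms of $E_0$ are the diagonal ones. So the Sobolev inequality and the normalizations in (\ref{eigen}) give
\begin{equation}\label{L4}
\|U^*U-1\|_{L^4}+\|\det U-1\|_{L^4}\le C\e .
\end{equation}

Rescale around any sequence of points. A subsequence converges to an ideal instanton with a bounded harmonic $U$, smoothly away from the ideal points. By (\ref{L4}), this $U$ is a framing. If the total charge is zero, then $U$ is constant and special unitary.

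A non-trivial limit carries at least one unit of charge. So we can choose a subsequence and a collection of centres $x_i$, with non-trivial limits and with mutual distances large compared with $\e$, whose number is maximal. All other limits are then trivial. It follows that, for large $R$ and small $\e$, the set $\Omega_R$ has no ideal point and $U$ is as close as we please to a special unitary map on it.

Thus $U$ identifies the bundle with $E_0$ over $\Omega_R$. So $l$ is the sum over the balls of the relative second Chern numbers and the numbers of ideal points. By the Chern--Weil formula the $i$-th ball contributes $k_i$. This proves (a).

The total mass of curvature which concentrates in the limit corresponds to charge $l$. By (a) none of it lies in the necks $B(x_i,\delta)\setminus B(x_i,R\e)$. So $\|F_A\|$ is small on the necks when $R$ is large and $\delta,\e$ are small.

The 1-form $\nabla U$ satisfies $|d_A\nabla U|\le C(|F_A|+1)$ and $d_A^*\nabla U=U\Lambda$. Multiply it by a function supported in the necks, which is cut off at the scales $R\e$ and $\delta$. Apply the Weitzenb\"ock formula and the Sobolev inequality. The curvature term can be absorbed, and the cut-off contributes at most $C(1/R+\e/\delta)$. Away from the points $x_i$ we have $\nabla U\to0$ smoothly. Hence
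\begin{equation}\label{neck}
\lim_{R\to\infty}\limsup_{\e\to0}\|\nabla U\|_{L^4(\Omega_R)}=0 .
\end{equation}

On $\Omega_R$ we have $|a|+|\nabla f|\le C|\nabla U|$, and $\|f\|_{L^4}\le C\e$ by (\ref{L4}). Let $\beta$ be a logarithmic cut-off function, supported in $\Omega_R$ and equal to $1$ on $\Omega_{R^2}$. Then $\|d\beta\|_{L^4}$ and $\|\nabla d\beta\|$ tend to zero as $R\to\infty$.

Let ${\cal L}_0$ be the linearization of (\ref{eigen}) and (\ref{curv}) at $A_0$, in the gauge (\ref{ugauge}). It is invertible from $W^{1,4/3}\oplus W^{2,4/3}$ to $L^{4/3}$, with the finite dimensional summands added. By the equations, ${\cal L}_0(\beta a,\beta f,\Lambda,v')$ is a sum of the following terms.

\noindent$\bullet$ Terms bounded by $|d\beta||\nabla U|+|\nabla d\beta||f|+\beta|\nabla U|^2$. By H\"older's inequality and (\ref{neck}), their $L^{4/3}$ norms are small multiples of $\e$.

\noindent$\bullet$ Terms bounded by $|f||\nabla(\beta a)|$. These can be absorbed, because $f$ is uniformly small.

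\noindent$\bullet$ Terms bounded by $\beta|f|^2+(1-\beta+\beta|f|)(|v'|+|\Lambda|)$. Their norms are $o(\e+|v'|)$.

\noindent$\bullet$ Errors in the finite dimensional conditions. These are bounded by the integral of $|\nabla U|+1$ outside $\Omega_{R^2}$ and the integral of $|f||\nabla U|+|f|^2$ over $\Omega_R$. So they are $o(\e)$.

This proves (b). Since $W^{1,4/3}\subset L^2$, no size is lost on $\Omega_R$ as $R\to\infty$. None is lost at the ideal points of the limits either. Indeed, for a test function $\phi$,
\[
\int\phi|\nabla U|^2=\int\phi\,\langle U\Lambda,U\rangle-\tfrac12\int(d^*d\phi)|U|^2 ,
\]
and after rescaling the right side converges by bounded convergence. This proves (c).
\end{proof}

The same proof applies to a sequence of framed instantons on $\R^4$ of bounded charge and size. One takes $\e=1$ and replaces the estimate for ${\cal L}_0$ by the homogeneous estimate on flat space. Such a sequence therefore subconverges, modulo translations, to a finite list of ideal framed instantons, with no loss of total charge or size.

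\subsection{Gluing}

Let ${\cal C}$ be the set of unordered lists of pairs $(x_i,c_i)$ of the following kind. The $x_i$ are distinct points of $X$. Each $c_i$ is a framed instanton on $T_{x_i}X$ modulo translations, framed by the fibre of $E_0$. The charges are positive and add up to $l$. Then ${\cal C}$ is an oriented manifold of dimension $4Nl$.

\begin{The}\label{gluing}
Every point of ${\cal C}$ has a neighbourhood $O$ with the following property. For small $\e$ there is an orientation preserving open embedding $\#_\e$ of $O$ into the set of regular solutions, such that $\#_\e(c)$ has geometric limit $c$, uniformly in $c$. Every sequence of solutions with geometric limit $c\in O$ is eventually of the form $\#_\e(c_\e)$, with $c_\e\to c$.
\end{The}
\begin{proof}
In each framed moduli space choose a local slice for the translations. Choose also local coordinates $g_i$ on the moduli space which are gauge invariant functions of the restriction of $(A,U)$ to a ball.

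Let $\rho$ be the distance from $x_i$, and trivialize $E_0$ radially. Scale the representative of $c_i$ in the slice by $\e$, and write it in the gauge (\ref{ugauge}) outside a ball of radius comparable to $\e$. Cut it off at a fixed radius and add it to $(A_0,1)$. Cut off the connection form of $A_0$ at a radius comparable to $\e$. The result $(\hat A,\hat U)$ satisfies the differential equations with error $O(\e^2/(\e+\rho)^2)$, and the finite dimensional conditions with error $O(\e^2)$.

We solve for $(\hat A+a,\hat U+f,\Lambda,v')$, now with $f$ arbitrary and $\Lambda$ complex. We impose the gauge condition $d_{\hat A}^*a=(f\hat U^*)_{\su}$. We also require that $g_i$, evaluated on the configuration rescaled at $x_i$, equal $g_i(c_i)$. Put
\[
\|\cdot\|_k=\e^{-1}\|\cdot\|_{W^{k,4/3}}+\e^{2/3}\|\cdot\|_{W^{k,3}} .
\]
We use $k=1$ for $a$, $k=2$ for $f$, and $k=0$ for the differential equations. We weight $\Lambda$, $v'$ and the finite dimensional conditions in (\ref{eigen}) and (\ref{curv}) by $\e^{-1}$.

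In these norms the error is $O(\e)$. The Kato and Sobolev inequalities give $\|a\|_{L^4}\le C\|a\|_1$ and $\|f\|_{L^\infty}+\|\nabla f\|_{L^4}\le C\|f\|_2$. So the non-linear terms have uniformly bounded derivatives.

The linearization has index zero by excision. Suppose that it has no uniformly bounded inverse, and take unit vectors whose images tend to zero. Divided by $\e$, they converge weakly on $X$ to an element of the kernel at $A_0$, which is zero. Rescaled at $x_i$, they converge weakly to a solution with $a\in L^2$ and $f\in L^4$. This is a tangent vector to the framed moduli space killed by $dg_i$, so it is also zero.

By local elliptic estimates, the part of the norm with exponent $4/3$ then tends to zero outside the necks. On the necks the operator is a small perturbation of the flat one, so it tends to zero there too. The part with exponent $3$ is controlled by this, through elliptic estimates on balls of radius $\e$. This is a contradiction. The inverse function theorem now gives a solution $\#_\e(c)$, unique in a ball of fixed radius and at distance $O(\e)$ from $(\hat A,\hat U)$.

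Now take a sequence with geometric limit $c$. Consider the value of $g_i$ as a function of the centre of rescaling $\exp_{x_i}(\e y)$. As a function of $y$ it converges in $C^1_{loc}$ to the translation orbit of $c_i$. This orbit is proper and meets the slice once, transversely. So there is a unique centre for which the value lies in the slice. These centres and values define $c_\e$, and their uniqueness shows that $\#_\e$ is injective.

The solution is at distance $o(1)$ from the approximate solution for $c_\e$. On the balls $B(x_i,R\e)$ this follows from smooth convergence. On $\Omega_R$ it follows from Theorem \ref{limits}(b) and local elliptic estimates.

The operator $\chi\mapsto\nabla^*\nabla\chi+(\chi\hat U\hat U^*)_{\su}$ is uniformly invertible from $\|\cdot\|_2$ to $\|\cdot\|_0$, by the argument above. So a small gauge transformation achieves the gauge condition, and uniqueness shows that the solution is $\#_\e(c_\e)$.

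Invariance of domain shows that $\#_\e$ is open. The identification of determinant lines given by the $dg_i$ is the excision isomorphism which defines the addition of instantons. So orientations agree.
\end{proof}

\section{Donaldson and Seiberg--Witten invariants}

In this section we show that $Z$ is universal, and deduce the results stated in the introduction.

\begin{The}\label{universal}
The function $Z$ depends only on $N$, $l$, the roots chosen at the marked points, $\chi(X)$, $\sigma(X)$, and the intersection numbers among the classes $c_1(L_i)$, $c_1(W_j)$ and $h_m$.
\end{The}
\begin{proof}
Suppose that $X$ and $X'$ carry data with the same numbers. The tangent bundle, the $\mathrm{Spin}^c$ structures and the line bundles define maps to $BG$, where $G$ is the product of $\mathrm{Spin}^c(4)$ and a torus. The homology of $BG$ is torsion-free, and $\Omega^{SO}_4(BG)\cong\Z\oplus H_4(BG)$. So the given numbers determine the bordism class.

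Let ${\cal X}$ be an oriented bordism from $X$ to $X'$ over $BG$. It carries a rank four bundle ${\cal T}$ which extends the two tangent bundles, and all the other bundles extend as well. Extend the surfaces $\Sigma$ as zero sets of generic sections, and the points $\Sigma$ as disjoint arcs. Choose a generic Morse function ${\cal X}\to[0,1]$ with $X$ and $X'$ as its extreme levels. We construct a finite dimensional problem on the levels, and compare it with the reduced problem at the two ends.

\medskip
{\em Limit configurations.} A {\em picture} at $x\in{\cal X}$ is a framed instanton on ${\cal T}_x$ of charge at most $l$ and size at most $1$. We do not divide by translations, and we discard ideal points. With the topology of weak convergence, the space of pictures is compact.

A {\em local expression} is a smooth gauge equivariant function of $x$ and of the values at the origin of finitely many iterated transports of $U$. The invariant local expressions separate pictures. We can also evaluate a local expression at a point $x$ of a solution on $X$, at scale $\e$, by pulling back under $y\mapsto\exp_x(\e y)$.

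A {\em limit configuration} consists of finitely many non-trivial framed instantons, called {\em clusters}, at points $x_i$ of one level. The total charge is at most $l$ and the total size at most $1$. Each missing unit of charge is assigned to a point of the same level. Each marked point is in one of three states:

\noindent$\bullet$ attached to a cluster with $x_i\in\Sigma$, at some position in ${\cal T}_{x_i}$ and with a flag;

\noindent$\bullet$ at a point of $\Sigma$ in the level, with the trivial picture and a flag;

\noindent$\bullet$ dropped, at a point of $\Sigma$ to which missing charge is assigned.

\noindent Each cluster, with its attached points, is taken modulo translations. By the remark after Theorem \ref{limits}, every sequence of limit configurations subconverges to another, with no loss of size.

Let $\phi$ be an invariant local expression which vanishes near the trivial pictures. Put
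\[
\zeta_\phi=\sum_i\int_{{\cal T}_{x_i}}\phi(\hbox{cluster $i$ centred at $y$})\,dy .
\]
For a solution on $X$, let $\zeta_\phi^\e$ be $\e^{-4}\int_X\phi$, with $\phi$ evaluated at scale $\e$. By Theorem \ref{limits}(a), $\zeta_\phi^\e$ converges to $\zeta_\phi$ under geometric limits.

The numbers $\zeta_\phi$ define a measure supported on finitely many translation orbits of pictures. If there is a cluster, this measure is not $T_c$-invariant, since otherwise the cluster would be abelian and hence flat. By compactness, finitely many $\phi$ of non-zero $T_c$-weight give a map $\zeta$ to a representation $Y$ which has no zero of total size $1$.

By Theorem \ref{limits}(c), for small $\e$ the map $\zeta^\e$ is bounded away from zero on $\{\|\nabla U\|=\e\}$, on both $X$ and $X'$. So we may use it in (\ref{loc}), with ${\cal N}=\{\|\nabla U\|\le\e\}$. Each coefficient of $e(Y)Z$ is then a count of expected dimension zero over a product ${\cal P}$ of projective spaces. We must show that these counts agree for $X$ and $X'$.

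\medskip
{\em The limit problem.} We perturb the equations as follows, with all terms depending on the point of ${\cal P}$. To $\zeta^\e$ we add a small section over ${\cal P}$. To each marked equation we add a local expression at the marked point, which also involves the flag. To the Dirac equation for $\Psi_j$ we add a source $\e^{-2}\psi_j$. Here $\psi_j$ is a local expression with values in $W_j^-\otimes E$ which vanishes near the trivial pictures.

The first two kinds of equation make sense for limit configurations. In place of the third we require, on each cluster, that $\psi_j$ be orthogonal to the $L^2$ harmonic negative spinors. These spinors form a space of complex dimension equal to the charge.

Consider a stratum of limit configurations on which no two clusters are identical. Different centres, in the same or in different clusters, give different pictures. So we can vary $\psi_j$ near any chosen point of any chosen cluster, and nowhere else. The other equations can be varied freely and independently. Hence the perturbations span the cokernel.

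The strata on which no charge is missing and no points coincide have expected dimension one, counting the choice of level. Missing charge costs at least two dimensions, by (\ref{codim}). A coincidence in ${\cal X}$ of a cluster with another cluster, or with an unattached marked point, costs four. Meeting a critical point of the Morse function costs at least two. If some clusters are identical, we keep one copy and transfer the attached points to it. This gives a solution with missing charge.

We now treat the strata in order, as in Section 2.3. After finitely many perturbations, the solutions form a compact oriented 1-manifold in the top strata. Its boundary consists of finitely many regular solutions over $X$ and $X'$. So the two signed counts of limit configurations are equal.

\medskip
{\em Comparison.} It remains to identify the count on $X$, for small $\e$, with the count of limit configurations. Take a sequence of solutions of the perturbed problem with $\e\to0$. By Theorem \ref{limits} it subconverges to a limit configuration, which satisfies the equation for $\zeta$ and the marked equations that are not dropped.

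The sources $\e^{-2}\psi_j$ are bounded in $L^2$. By (\ref{coercive}), the rescaled spinors $\e\Psi_j$ converge weakly on each cluster. The limit solves $D_A\Psi_j=\psi_j$, with $\Psi_j\in L^4$ and $\nabla\Psi_j\in L^2$. So the orthogonality condition holds, and the limit is one of the finitely many regular solutions. Its clusters form a point of ${\cal C}$.

Near this point, Theorem \ref{gluing} parametrizes the solutions of (\ref{eigen}) and (\ref{curv}) by an open set in ${\cal C}$, for each point of ${\cal P}$. We parametrize an attached marked point as $\exp_{x_i}(\e y)$. The condition that it lie on $\Sigma$ then converges to the condition $x_i\in\Sigma$.

The operator $\DD$ is injective, of index $-rl$. Cut off and rescale a basis of harmonic spinors on the clusters. By the weak convergence argument just given, the resulting $rl$ vectors span a complement to the image of $\DD$, with uniformly bounded projection. The same argument shows that the component of the source in this complement converges to the harmonic projection of $(\psi_j)$.

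So, in these coordinates, the remaining equations converge uniformly to the limit equations, and have the same local degree. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{formula}]
Choose the $m_j$ as in Proposition \ref{good}. Theorem \ref{residue} and Proposition \ref{abelian} express $D$ as a sum over the $\mathrm{Spin}^c$ structures $W_j\otimes L_j$, for $j=1,\dots,r$. Let $K_j$ be their first Chern classes, and let $d_j=\dim B_j$.

The integral over $B$ of a power series in $\nu$ is the coefficient of $\prod\nu_j^{d_j/2}$ times the product of the $r$ Seiberg--Witten invariants. It is zero if some $d_j$ is odd. In rational cohomology we have
\[
c_1(W_j)=c_1(\s_0)+2m_j\lambda,\qquad 2c_1(L_j)=K_j-c_1(W_j),\qquad c_1(L_N)=w-\sum_{j\le r}c_1(L_j).
\]
So $l$, $n_j$, $M_j$, $d_j$, the class $e$ and the sign in Proposition \ref{abelian} depend only on the data listed in the theorem. By Theorem \ref{universal}, so does $Z$. Taking the iterated residue, and the linear combination of Section 2.2, defines $P$. We set $P=0$ when $l<0$.
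\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\s_0$ and $\lambda$ on $X$. Every characteristic element of $H(X')$ comes from a $\mathrm{Spin}^c$ structure, so we can choose data on $X'$ which correspond to these under $\varphi$. Choose $m_1,\dots,m_r$ in turn, large enough for both manifolds. The two sums in Theorem \ref{formula} then agree term by term.
\end{proof}

\begin{Cor}
The following statements hold for every $N$ and every $w$ coprime to $N$.
\begin{enumerate}
\item If $SW_X=0$, then $D^N_{X,w}=0$. This applies when $b^+(X)$ is even, and when $X$ has a metric of positive scalar curvature.
\item Let $X$ be simply connected and contain a homologically essential torus which is a regular fibre of a cusp neighbourhood and has simply connected complement. Then the invariants $D^N$ of a knot surgery along this torus depend on the knot only through its Alexander polynomial.
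\item Let $X$ and $X'$ be minimal surfaces of general type with $b_1=0$ and $p_g>0$. Then every isometry $H(X)\to H(X')$ which preserves the canonical class preserves the invariants $D^N$.
\end{enumerate}
\end{Cor}
\begin{proof}
The first statement follows from Theorem \ref{formula} and the vanishing theorems in \cite{Wi}. Note that for odd $N$ the instanton moduli spaces have even dimension whatever the parity of $b^+$, so the case of even $b^+$ is not a matter of degrees.

Knot surgery multiplies the Seiberg--Witten invariant by the Alexander polynomial \cite{FS}. For a surface as in (3), with its canonical homology orientation, the invariant is supported on the canonical class and its negative, with values determined by $p_g$ \cite{Wi}. In both cases Theorem \ref{main} applies.
\end{proof}

\end{document}
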